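\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[hidelinks]{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\pp}{\mathbf{P}}
\newcommand{\ee}{\mathbf{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\hh}{\mathcal{H}^1}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cS}{\mathcal{S}}
\DeclareMathOperator{\dv}{div}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{coro}[lemma]{Corollary}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{rema}[lemma]{Remark}
\numberwithin{equation}{section}

\title{Sharp discrepancy for the planar Coulomb gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

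\begin{abstract}
We find the order of magnitude of the largest discrepancy between the planar Coulomb gas and its equilibrium measure over all windows with connected boundary of a given length. The result holds at all scales and for all inverse temperatures $\beta$ bounded away from zero. When $\beta\gtrsim\log n$, where $n$ is the number of particles, the discrepancy is of the order of the perimeter. This removes the logarithmic factors from a theorem of Marceca and Romero, and requires neither analyticity of the potential nor any regularity or connectedness of the droplet. We also show that the condition $\beta\gtrsim \log n$ is necessary for equidistribution, as conjectured by Ameur and Romero, and prove the Jancovici--Lebowitz--Manificat law, for general $\beta$, for all deviations exceeding a constant multiple of the perimeter.

The proofs rest on a penalized minimization, which turns a random sample into a nearly minimizing configuration by moving few particles.
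\end{abstract}

\maketitle

\section{Introduction}

Let $Q:\C\to\R\cup\{+\infty\}$ be an \emph{external potential}. The planar Coulomb gas with $n$ particles at \emph{inverse temperature} $\beta>0$ is the random configuration $\{z_j\}_{j=1}^n$ with law
\begin{align*}
d\pp_n^\beta=\frac{1}{Z_n^\beta}e^{-\beta H_n}\,dA(z_1)\cdots dA(z_n),\qquad
H_n=\sum_{j\ne k}\log\frac1{|z_j-z_k|}+n\sum_{j=1}^nQ(z_j),
\end{align*}
where $dA$ is area measure divided by $\pi$. For large $n$ the particles follow the \emph{equilibrium measure} $\mu$, the probability measure that minimizes
\[\iint\log\frac1{|z-w|}\,d\mu(z)\,d\mu(w)+\int Q\,d\mu.\]
Its support $S$ is a compact set called the \emph{droplet} \cite{SaTo}.

We write $\Delta=\partial\bar\partial$, and $B_r(z)$ for the open disk with center $z$ and radius $r$. The following conditions on $Q$ will be used.
\begin{enumerate}[label=(\roman*)]
\item\label{c1} $Q$ is lower semicontinuous, is finite on a set of positive capacity, and $\liminf_{z\to\infty}Q(z)/(2\log|z|)>1$.
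\item\label{c2} In a neighborhood of $S$, $Q$ is finite and continuous, and $\Delta Q\le\Lambda$ in the sense of distributions, for some constant $\Lambda\ge1$.
\item\label{c3} There are $p_*\in\C$ and $\lambda,\delta\in(0,1]$ such that $\mu\ge\lambda\,dA$ on $B_{2\delta}(p_*)$. In this case we put $B_*=B_\delta(p_*)$.
\end{enumerate}
Condition \ref{c3} is needed only for lower bounds. If $Q$ is $C^2$ near $S$, then \ref{c2} holds and $d\mu=\one_S\Delta Q\,dA$, so that \ref{c3} holds as soon as $\Delta Q>0$ at one interior point of $S$.

A \emph{window} is a nonempty bounded Borel set $\Omega\subseteq\C$. We measure windows in units of the interparticle distance $n^{-1/2}$, and define the \emph{discrepancy}
\[D_n(\Omega)=\#\big[\Omega/\sqrt n\big]-n\,\mu\big(\Omega/\sqrt n\big),\]
where $\#[\,\cdot\,]$ counts the particles in a set. Lebesgue measure is denoted by $|\cdot|$ and one-dimensional Hausdorff measure by $\hh$. Given a sequence $\beta_n$, almost sure statements refer to $\prod_n\pp_n^{\beta_n}$.

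\subsection{Discrepancies at low temperatures}
Ameur and Romero \cite{AmRo} proved that the gas is almost surely separated and equidistributed in the regime
\begin{align}\label{eq_lt}
\beta_n\ge c\log n,\qquad c>0,
\end{align}
extending results on Fekete points \cite{AmOC}. Marceca and Romero \cite[Theorem 1.1]{MaRo} then showed that under \eqref{eq_lt}, for each compact domain $\Omega$ with connected boundary and $|\Omega|\ge2$, almost surely,
\begin{multline}\label{eq_mr}
\limsup_{n\to\infty}\sup_{p\in\C}\Big|\#\big[p+\Omega/\sqrt n\big]-\tfrac n\pi\Delta Q(p)\big|(p+\Omega/\sqrt n)\cap S\big|\Big|\\
\le C\,\hh(\partial\Omega)\sqrt{\log|\Omega|}\,\log(1+\log|\Omega|).
\end{multline}
(The subtracted term is read as $0$ when $p$ is far from $S$.) Their theorem assumes that $Q$ is real-analytic and strictly subharmonic near $S$, and that $S$ is connected, has smooth boundary, and equals the coincidence set of the associated obstacle problem.

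Bounds of the order of the perimeter were known away from $\partial S$. See \cite{RoSe} for Fekete points, \cite{ArSe} for squares at distance $\gtrsim n^{-1/4}$ from $S^c$, and \cite[Theorem 1.2]{MaRo} for general windows at distance $\gtrsim n^{-1/2}\log n$ from $S^c$. For Fekete points on compact manifolds, where there is no boundary, see \cite{LeOC}. Our first result gives such a bound everywhere.

\begin{theorem}\label{tlow}
Let $Q$ satisfy Conditions \ref{c1} and \ref{c2}, and let $\beta_n\ge c\log n$. There is a constant $C=C(c,Q)$ such that almost surely, for all sufficiently large $n$,
\begin{align}\label{eq_low}
|D_n(\Omega)|\le C\big(1+\hh(\partial\Omega)\big)
\end{align}
holds simultaneously for all windows $\Omega$ with connected boundary. In particular, if $Q$ is $C^2$ near $S$, the right-hand side of \eqref{eq_mr} can be replaced by $C\,\hh(\partial\Omega)$.
\end{theorem}

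The window in \eqref{eq_low} can have any size and position, and may depend on $n$ and on the sample. The droplet may be disconnected and may have singular boundary points. The order $\hh(\partial\Omega)$ is optimal, even for fixed windows as in \eqref{eq_mr}; see Proposition \ref{pcomb}. Windows with disconnected boundary are treated in Theorem \ref{tgen} and Remark \ref{rdisc}, and Fekete points in Remark \ref{rfek}.

\subsection{Discrepancies at general temperatures}
Theorem \ref{tlow} is a special case of a two-sided estimate for the maximal discrepancy
\[\cD_n(L)=\sup\big\{|D_n(\Omega)|:\ \Omega\text{ a window},\ \partial\Omega\text{ connected},\ \hh(\partial\Omega)\le L\big\}.\]
Its size is governed by the function
\begin{align*}
\Psi(L,\tau)=L+(\tau L^2)^{1/3}+\Big(\frac{\tau}{\log(e+\tau/L^4)}\Big)^{1/2}.
\end{align*}

\begin{theorem}\label{tall}
Let $Q$ satisfy Conditions \ref{c1} and \ref{c2}, and let $\beta_0>0$. There are positive constants $C,\varepsilon,n_0$, depending only on $Q$ and $\beta_0$, such that the following hold for $n\ge n_0$, $\beta\ge\beta_0$ and $\tau=\beta^{-1}\log n$.
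\begin{enumerate}[label=(\alph*)]
\item With probability at least $1-n^{-2}$,
\[\cD_n(L)\le C\,\Psi(L,\tau)\qquad\text{for all }L\ge1.\]
\item If \ref{c3} also holds, then with probability at least $1-n^{-\varepsilon}$,
\[\cD_n(L)\ge C^{-1}\Psi(L,\tau)\qquad\text{for all }1\le L\le\sqrt n.\]
\end{enumerate}
\end{theorem}

Thus the maximal discrepancy is of the order of the perimeter exactly when $L\gtrsim\beta^{-1}\log n$. For fixed $\beta$ this covers all $L\ge\log n$.

It was conjectured in \cite{AmRo} that \eqref{eq_lt} is the true threshold for equidistribution; see also the introductions of \cite{AmMaRo,MaRo}. The analogous statement for Gaussian ensembles on the line was proved in \cite{AmMaRo}, and the failure of separation for fixed $\beta$ is contained in \cite{Th}. The proof of Theorem \ref{tall}(b) settles the planar question for inverse temperatures bounded below.

\begin{coro}\label{cnec}
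Let $Q$ satisfy Conditions \ref{c1} to \ref{c3}, and suppose that $\inf_n\beta_n>0$ and $\liminf_n\beta_n/\log n=0$. Then, almost surely, there are convergent sequences $p_n,p_n'\in\overline{B_*}$ such that for every $L\ge2$,
\[\liminf_{n\to\infty}\#\big[B_{L/\sqrt n}(p_n)\big]=0,\qquad \limsup_{n\to\infty}\#\big[B_{L/\sqrt n}(p_n')\big]=\infty.\]
In particular, the lower Beurling--Landau density along $p_n$ is zero, the upper one along $p_n'$ is infinite, and the gas is not uniformly separated.
\end{coro}

\subsection{Large charge fluctuations}
Theorem \ref{tall} reflects the tail of the discrepancy in a single window. Define
\begin{align*}
\Phi(t,L)=\frac{t^3}{L^2+t}\,\log\Big(e+\frac t{L^2}\Big).
\end{align*}

\begin{theorem}\label{tjlm}
Let $Q$ satisfy Conditions \ref{c1} and \ref{c2}, and let $\beta_0>0$. There are positive constants $C,\varepsilon,n_0$, depending only on $Q$ and $\beta_0$, such that the following hold for $n\ge n_0$ and $\beta\ge\beta_0$.
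\begin{enumerate}[label=(\alph*)]
\item If $L\ge1$, $\Omega$ is a window with connected boundary, $\hh(\partial\Omega)\le L$ and $t\ge CL$, then
\[\pp_n^\beta\big(|D_n(\Omega)|\ge t\big)\le e^{-\beta\Phi(t,L)/C}.\]
\item Assume also \ref{c3}. If $B=B_L(x)$ with $x\in\sqrt nB_*$, $2\le L\le\varepsilon\sqrt n$ and $2L\le t\le\varepsilon n$, then
\[\pp_n^\beta\big(D_n(B)\ge t\big)\ge e^{-C\beta\Phi(t,L)}.\]
The same bound holds for the event $D_n(B)\le-t$, provided that $t\le n\mu(B/\sqrt n)$.
\end{enumerate}
\end{theorem}

For disks in the bulk, large $L$, and $t=L^\alpha\le\varepsilon n$, this gives
\[-\log\pp_n^\beta\big(|D_n(B)|\ge L^\alpha\big)\asymp
\begin{cases}\beta L^{3\alpha-2}&\text{if }1<\alpha\le2,\\ \beta L^{2\alpha}\log L&\text{if }\alpha>2.\end{cases}\]
These are the rates predicted by Jancovici, Lebowitz and Manificat \cite{JLM}. Their law has been verified for the Ginibre ensemble \cite{Sh,FeLa}, for the zeros of the Gaussian entire function \cite{NSV}, and for the hierarchical Coulomb gas \cite{NiYa}. The case of general $\beta$ is listed as open in \cite{Le}. There, the closest results known to us are upper bounds. The local laws of Armstrong and Serfaty \cite{ArSe} give the rate $t^3/L^2$ for squares in the bulk when $L^{4/3}\ll t\lesssim L^2$. Thoma \cite{Th} treats $t\gg L^2$ in any position, and also has one-sided estimates for $t\gtrsim L^{4/3}\log L$.

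\subsection{Technical overview and methods}
The proof of \eqref{eq_mr} goes through sampling inequalities, Toeplitz operators and the boundary asymptotics of reproducing kernels. We use Gauss's law instead: the discrepancy is the flux of the electric field through $\partial\Omega$, so a bounded field gives a bound of the order of the perimeter. This link between bounded fields and equidistribution is the theme of \cite{SoTs}. There are three steps.

First, suppose that moving a single particle cannot lower the energy by more than about $r^2$. We prove that the field, averaged at the microscopic scale $r$, is then $O(r)$. The one-particle optimality condition is a bound on weighted Lagrange polynomials as in \cite{Am,AmRo}, and it also underlies Lieb's separation argument (see \cite{RoSe}). To handle an arbitrary droplet, we truncate the electric potential by logarithmic barriers. The truncations are sub- or superharmonic in the whole plane and have Riesz mass $O(r^2)$.

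Second, we show that outside an event of probability $e^{-\beta r^2s}$, a sample acquires this property near $\partial\Omega$ after $O(s)$ of its particles are moved. Here $s$ is at least the area of the $r$-neighborhood of $\partial\Omega$. The new configuration minimizes the energy plus a penalty for each particle moved, as in Ekeland's variational principle \cite{Ek}. The number of moves is controlled by a resampling inequality. It combines a many-particle version of the exchange argument of Ameur \cite{Am} with the isotropic averaging of Lebl\'e and Thoma \cite{Le,Th}. Taking $s\asymp r(L+r)\asymp t$ gives the rate $r^2s\asymp t^3/(L^2+t)$.

Third, for the lower bounds we push a layer of particles of width $\asymp r$ across a circle, as in the physical picture of \cite{JLM}. The field estimate bounds the cost in energy, and the same resampling inequality converts it into a probability.

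\subsection{Further remarks}
Our estimates identify orders of magnitude and not constants. They do not cover $\beta\to0$, nor deviations smaller than the perimeter. In particular, we do not prove the prediction of \cite{JLM} for $1/2<\alpha\le1$, and we do not decide whether disks satisfy a better bound than \eqref{eq_low}.

\subsection*{Organization}
Section \ref{spre} collects notation and elementary facts. Section \ref{sfield} contains the deterministic field estimate. The upper bounds, including Theorem \ref{tlow}, are proved in Section \ref{sup}. The lower bounds and Corollary \ref{cnec} are proved in Section \ref{slow}.

\section{Preliminaries}\label{spre}

\subsection{Notation and basic facts}
From now on $Q$ satisfies \ref{c1} and \ref{c2}, $\beta\ge\beta_0$, and $n\ge n_0(Q,\beta_0)$ is large. In particular, $Z_n^\beta<\infty$ by \ref{c1}. We write $\pp=\pp_n^\beta$. Constants, including those implicit in $\lesssim$ and $\asymp$, depend only on $Q$ and $\beta_0$ unless a subscript indicates otherwise. Integrals with no indicated measure are taken with respect to Lebesgue measure. For $T\subseteq\C$ and $r>0$ let
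\[T_r=\{x:\ d(x,T)<r\},\qquad \chi_r=\frac{\one_{B_r(0)}}{\pi r^2},\qquad \phi_r=\chi_r*\chi_r.\]
The function $\phi_r$ is a radial probability density that vanishes outside $B_{2r}(0)$, and $|\nabla\phi_r|\lesssim r^{-3}$.

We use the following characterization of $\mu$ \cite[Theorem I.1.3]{SaTo}. For a suitable additive constant, the function $\check Q=2\log|\cdot|*\mu+\mathrm{const}$ satisfies $\check Q\le Q$ outside a set of capacity zero, and $\check Q\ge Q$ on $S$.

\begin{lemma}
We have $\mu\le4\Lambda\,dA$.
\end{lemma}
\begin{proof}
Let $z\in S$ and let $s$ be small. The mean of $\check Q$ on $\partial B_s(z)$ is at most that of $Q$, which by \ref{c2} is at most $Q(z)+\Lambda s^2\le\check Q(z)+\Lambda s^2$. By Jensen's formula, $2\int_0^s\mu(B_t(z))\,dt/t\le\Lambda s^2$. Hence $\mu(B_{s/e}(z))\le4\Lambda(s/e)^2$, and the claim follows by differentiation of measures.
\end{proof}

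We rename $4\Lambda$ as $\Lambda$. By the lemma $\check Q$ is continuous, so $\check Q\le Q$ everywhere near $S$, with equality on $S$. Replacing $Q$ by $\max\{Q,\check Q\}$ changes it only on a set of capacity zero away from $S$, and affects neither $\mu$ nor $\pp$. We therefore assume that $Q\ge\check Q$ everywhere.

\begin{lemma}\label{lsub}
Let $u$ be subharmonic on $\C$ and equal to $b\log|x|+\mathrm{const}$ for large $|x|$. Then for $x\in\C$, $s,r>0$ and $K\ge1$,
\[\max_{\overline{B_{Ks}(x)}}u\le\max_{\overline{B_s(x)}}u+b\log K,\qquad |\nabla(u*\chi_r)(x)|\le b/r.\]
\end{lemma}
\begin{proof}
The function $u-b\log|\cdot-x|$ is subharmonic and bounded above outside $B_s(x)$, so the maximum principle gives the first bound. By Liouville's theorem, $u$ is a constant plus the convolution of $\log|\cdot|$ with a positive measure of mass $b$. The second bound follows because $|\nabla(\log|\cdot|*\chi_r)|\le1/r$.
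\end{proof}

\subsection{Microscopic coordinates}
Let $X=(x_1,\dots,x_n)$ with $x_j=\sqrt n\,z_j$, and put
\[\Sigma=\sqrt n\,S,\qquad m(\Omega)=n\mu(\Omega/\sqrt n),\qquad \nu_X=\sum_j\delta_{x_j},\qquad D_X=\nu_X-m.\]
Then $m\le\Lambda\,dA$ and $D_n(\Omega)=D_X(\Omega)$. The law of $X$ has density proportional to $e^{-\beta H}$, where
\[H(X)=-\sum_{i\ne j}\log|x_i-x_j|+\sum_jV(x_j),\qquad V(x)=nQ(x/\sqrt n).\]
Since $n$ is large, $V-\Lambda|x|^2$ is superharmonic on the $2$-neighborhood of $\Sigma$. Moreover,
\begin{align}\label{eq_zeta}
V=2\log|\cdot|*m+\zeta+\mathrm{const},\qquad \zeta(x)=n(Q-\check Q)(x/\sqrt n),
\end{align}
where $\zeta\ge0$, and $\zeta=0$ on $\Sigma$. We define the potentials
\[h=\log|\cdot|*(\nu_X-m),\qquad h_j=\log|\cdot|*(\nu_X-\delta_{x_j}-m).\]
Note that $h(x)\to0$ as $x\to\infty$. Let $f$ be $h$, or $h$ with some of the point charges omitted. Then $f$ is subharmonic off $\Sigma$, and $f+\Lambda|x|^2/2$ is subharmonic on $\C$. Consequently,
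\begin{align}\label{eq_mean}
\text{the means of $f$ over $\partial B_s(x)$ and $B_s(x)$ are at least } f(x)-\Lambda s^2/2.
\end{align}
Let $X^{j\to y}$ denote $X$ with $x_j$ replaced by $y$. If $H(X)<\infty$, then \eqref{eq_zeta} gives
\begin{align}\label{eq_move}
H(X)-H(X^{j\to y})=2h_j(y)-2h_j(x_j)+\zeta(x_j),\qquad y\in\Sigma.
\end{align}

\subsection{Elementary estimates}

\begin{lemma}\label{lgeo}
Let $T\subseteq\C$ be bounded and nonempty, and let $r>0$.
\begin{enumerate}[label=(\alph*)]
\item $|T_{Kr}|\lesssim K^2|T_r|$ for $K\ge1$, and $\int(1+d(x,T)/r)^{-3}\,dx\lesssim|T_r|$.
\item If $T$ is compact and connected and $\hh(T)\le L$, then $T$ has diameter at most $L$, and $|T_r|\lesssim r(L+r)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $F$ be a maximal $r$-separated subset of $T$. The disks $B_{r/2}(x)$, $x\in F$, are disjoint and lie in $T_r$, while the disks $B_{(K+1)r}(x)$ cover $T_{Kr}$. This gives the first bound in (a), and the second follows by summing over dyadic values of $K$.

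For (b), let $x,y\in T$. The $1$-Lipschitz map $|\cdot-x|$ sends $T$ onto an interval containing $[0,|x-y|]$. Hence $\hh(T\cap B_s(x))\ge s$ for $s\le|x-y|$. This bounds the diameter and shows that $\#F\le1+2L/r$.
\end{proof}

Both $\Phi$ and $\Psi$ change by a bounded factor when $L$ does. We also need the following.

\begin{lemma}\label{lphi}
For $L,K\ge1$ and $t,\tau>0$,
\[K^2\Phi(t,L)\le\Phi(Kt,L)\le K^4\Phi(t,L),\qquad \Phi(\Psi(L,\tau),L)\asymp L+\tau.\]
\end{lemma}
\begin{proof}
The first claim follows from the definition and the bound $\log(e+Ku)\le K\log(e+u)$. If $\tau\le L^4$, then $\Psi\asymp((L+\tau)L^2)^{1/3}\lesssim L^2$, so $\Phi(\Psi,L)\asymp\Psi^3/L^2\asymp L+\tau$. If $\tau=uL^4$ with $u\ge1$, then $\Psi\asymp L^2\sqrt{u/\log(e+u)}\gtrsim L^2$, so $\Phi(\Psi,L)\asymp\Psi^2\log(e+u)\asymp\tau$.
\end{proof}

\section{The electric field of stable configurations}\label{sfield}

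\subsection{A pointwise bound}
Given $X$ and $r\ge1$, the \emph{averaged electric field} is $E=\nabla(h*\phi_r)$. It is continuous and satisfies $\dv E=2\pi\,\phi_r*D_X$.

\begin{prop}\label{pfield}
Let $x_0\in\C$, $r\ge1$, $a\ge r^2$, and $w(x)=a\big(1+\log^+(|x-x_0|/r)\big)$. Suppose that the points of $X$ are distinct and that
\[h_j(y)-h_j(x_j)\le w(x_j)+w(y),\qquad y\in\Sigma,\quad 1\le j\le n.\]
Then $|E(x_0)|\lesssim a/r$ and $\nu_X(B_r(x_0))\lesssim a$.
\end{prop}

\begin{proof}
We may take $x_0=0$. The function $w$ is subharmonic and $(a/r)$-Lipschitz, and $w\ge a\ge1$. Define the finite quantities
\[\gamma=\max_\Sigma\,(h-2w),\qquad h^*(x)=\max_{\overline{B_{2r}(x)}}h.\]

\noindent\emph{Step 1: The upper barrier.} We claim that for all $x\in\C$ and $A\ge1$,
\begin{align}\label{eq_claim}
h^*(x)\ge\gamma-Aw(x)\quad\Longrightarrow\quad\int_{B_{2r}(x)}|h-h^*(x)|\lesssim A\,w(x)\,r^2.
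\end{align}
Let $u=\max\{h,\gamma+a+2w\}$. Since $h$ is upper semicontinuous and vanishes at infinity, $u=\gamma+a+2w$ near $\Sigma$ and near infinity. Off $\Sigma$, $u$ is a maximum of two subharmonic functions. So $u$ is subharmonic on $\C$, and Lemma \ref{lsub} applies with $b=2a$.

Under the hypothesis in \eqref{eq_claim}, $u\le h^*(x)+(A+7)w(x)$ on $\overline{B_{2r}(x)}$. Therefore
\[h\le u\le h^*(x)+(A+10)w(x)\qquad\text{on }B_{7r}(x).\]
Choose $x'\in\overline{B_{2r}(x)}$ with $h(x')=h^*(x)$. Then $B_{2r}(x)\subseteq B_{5r}(x')\subseteq B_{7r}(x)$. On $B_{5r}(x')$ the function $h-h^*(x)$ is at most $(A+10)w(x)$, and by \eqref{eq_mean} its mean is at least $-13\Lambda r^2$. So the mean of its absolute value is at most $2(A+10)w(x)+13\Lambda r^2$. This proves \eqref{eq_claim}.

\smallskip
\noindent\emph{Step 2: The lower barrier.} Since $\log(|y-x_j|/r)\le w(y)+w(x_j)$, the hypothesis gives
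\[h(y)-2w(y)\le h_j(x_j)+\log r+2w(x_j),\qquad y\in\Sigma.\]
Thus $h_j(x_j)+\log r\ge\gamma-2w(x_j)$. By \eqref{eq_mean} applied to $h_j$, the mean of $h$ on $\partial B_r(x_j)$ is at least $\gamma-(2+\Lambda)w(x_j)$. If $|x-x_j|\le r$, then $w(x_j)\le2w(x)$, and hence $h^*(x)\ge\gamma-(4+2\Lambda)w(x)$. Put $\bar h=h*\chi_r$. By \eqref{eq_claim}, there is a constant $A_0\ge1$ such that
\begin{align}\label{eq_bar}
\bar h>\gamma-A_0w\qquad\text{on }U=\bigcup_j\overline{B_r(x_j)}.
\end{align}
The function $\bar h$ is continuous, is superharmonic off $U$, and vanishes at infinity. Hence $v=\min\{\bar h,\gamma-A_0w\}$ equals $\gamma-A_0w$ near $U$ and near infinity, and is superharmonic on $\C$. Lemma \ref{lsub}, applied to $-v$, gives
\begin{align}\label{eq_v}
|\nabla(v*\chi_r)(0)|\le A_0a/r.
\end{align}

\noindent\emph{Step 3: Conclusion.} Suppose first that $h^*(0)<\gamma-A_0a$. Then $\bar h<\gamma-A_0w$ on $\overline{B_r(0)}$, and therefore on a neighborhood of this disk. By \eqref{eq_bar} the disk contains no particles. Also $E(0)=\nabla(v*\chi_r)(0)$, so \eqref{eq_v} bounds the field.

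Otherwise, \eqref{eq_claim} gives $\int_{B_{2r}(0)}|h-h^*(0)|\lesssim ar^2$. Since $|\nabla\phi_r|\lesssim r^{-3}$, we get $|E(0)|\lesssim a/r$. Finally, test the equation $\dv\nabla h=2\pi(\nu_X-m)$ against a smooth function between $\one_{B_r(0)}$ and $\one_{B_{2r}(0)}$ whose second derivatives are $O(r^{-2})$. This gives $\nu_X(B_r(0))\le m(B_{2r}(0))+O(a)\lesssim a$.
\end{proof}

\subsection{Discrepancy of stable configurations}
To a bounded nonempty set $T\subseteq\C$ and a scale $r\ge1$ we attach the weights
\[\omega(x)=C_0r^2\Big(1+\log\Big(1+\frac{d(x,T)}r\Big)\Big),\qquad \rho(x)=\Big(1+\frac{d(x,T)}r\Big)^{-4}.\]
The constant $C_0\ge\max\{1,4/\beta_0\}$ is fixed in Lemma \ref{lsmear}, whose proof does not depend on this section. We write $\nu_X(\rho)=\sum_j\rho(x_j)$.

\begin{definition}
A configuration $X$ is \emph{$(T,r)$-stable} if $H(X)<\infty$ and
\[H(X)-H(X^{j\to y})\le2\omega(x_j)+2\omega(y),\qquad y\in\Sigma,\quad1\le j\le n.\]
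\end{definition}

\begin{coro}\label{cstable}
If $X$ is $(T,r)$-stable, then for every $x\in\C$ and every window $\Omega$,
\begin{gather}
|E(x)|\lesssim\omega(x)/r,\qquad\nu_X(B_r(x))\lesssim\omega(x),\label{eq_s1}\\
\nu_X(\rho)\lesssim|T_r|,\label{eq_s2}\\
|D_X(\Omega)|\lesssim r^{-2}\int_{(\partial\Omega)_{5r}}\omega.\label{eq_s3}
\end{gather}
In particular, $|D_X(\Omega)|\lesssim|T_r|$ whenever $\partial\Omega\subseteq T$.
\end{coro}

\begin{proof}
For all $x,x_0$ we have $\omega(x)\le2\omega(x_0)(1+\log^+(|x-x_0|/r))$. By \eqref{eq_move} and $\zeta\ge0$, Proposition \ref{pfield} applies at every $x_0$ with $a=2\omega(x_0)$. This gives \eqref{eq_s1}. Next, by Lemma \ref{lgeo}(a),
\[\nu_X(\rho)\lesssim r^{-2}\int\rho(x)\,\nu_X(B_r(x))\,dx\lesssim\int(1+d(x,T)/r)^{-3}\,dx\lesssim|T_r|.\]

To prove \eqref{eq_s3}, let $f(x)=\min\{1,(3-d(x,\Omega)/r)^+\}$. Then
\[\one_\Omega\le f*\phi_r\le\one_\Omega+\one_{(\partial\Omega)_{5r}},\qquad|\nabla f|\le r^{-1}\one_{(\partial\Omega)_{5r}}.\]
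Integrating by parts,
\[D_X(\Omega)\le m((\partial\Omega)_{5r})+\int f*\phi_r\,dD_X=m((\partial\Omega)_{5r})-\frac1{2\pi}\int\nabla f\cdot E.\]
By \eqref{eq_s1} and $\omega\ge r^2$, this is bounded by the right-hand side of \eqref{eq_s3}. The same argument bounds $D_X(\Omega^c)=-D_X(\Omega)$: in that case $f-1$ has compact support, and $D_X$ has total mass zero. The last assertion follows from Lemma \ref{lgeo}(a).
\end{proof}

\begin{rema}\label{rfek}
A minimizer of $H$ is $(T,1)$-stable for every $T$. Hence Fekete configurations satisfy $|D_n(\Omega)|\lesssim|(\partial\Omega)_1|$ for all windows, and by Lemma \ref{lgeo}(b) they satisfy \eqref{eq_low}. Here the inequality $Q\ge\check Q$ has to be assumed everywhere, because minimizers are sensitive to changes of $Q$ on sets of capacity zero. It is automatic if $Q$ is continuous.
\end{rema}

\section{Upper bounds for the discrepancy}\label{sup}

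\subsection{Resampling}
Fix $T$ and $r$ as above. We call $X'$ a \emph{modification} of $X$ if $x_j'\in\Sigma\cup\{x_j\}$ for every $j$. The set of moved particles and the cost of the modification are
\[J(X,X')=\{j:\ x_j'\ne x_j\},\qquad W(X,X')=\sum_{j\in J(X,X')}\big(\omega(x_j)+\omega(x_j')\big).\]
A modification of a modification of $X$ is again a modification of $X$. The cost $W$ satisfies the triangle inequality, and
\begin{align}\label{eq_count}
W(X,X')\ge2C_0r^2\,\#J(X,X').
\end{align}

For $J\subseteq\{1,\dots,n\}$ and $Y\in\C^J$, let $X^{J,Y}$ denote $X$ with $x_j$ replaced by $y_j$ for all $j\in J$. For a Borel set $\cA\subseteq\C^n$ and a configuration with $H(X)<\infty$, define
\[G_\cA(X)=\sum_J\frac1{(\#J)!}\int_{\C^J}\one_\cA(X^{J,Y})\,e^{\beta(H(X)-H(X^{J,Y}))}\prod_{j\in J}\rho(x_j)\rho(y_j)\,dA(y_j).\]
We write $G=G_{\C^n}$ and $M=\int\rho\,dA$. By Lemma \ref{lgeo}(a), $M\lesssim|T_r|$.

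\begin{lemma}\label{lswap}
$\ee\big[e^{-\nu_X(\rho)}G_\cA(X)\big]\le e^{eM}\,\pp(\cA)$.
\end{lemma}
\begin{proof}
The factor $e^{\beta H(X)}$ cancels the Boltzmann weight of $X$. We drop the restriction $H(X)<\infty$, which can only increase the integral, and in the term indexed by $J$ we interchange the variables $x_j$ and $y_j$ for $j\in J$. This bounds the left-hand side by
\[\ee\Big[\one_\cA(X)\sum_J\frac1{(\#J)!}\int_{\C^J}e^{-\nu_{X^{J,Y}}(\rho)}\prod_{j\in J}\rho(x_j)\rho(y_j)\,dA(y_j)\Big].\]
Since $0<\rho\le1$, we have $\nu_{X^{J,Y}}(\rho)\ge\nu_X(\rho)-\#J$. So the sum is at most
\[e^{-\nu_X(\rho)}\sum_J\frac{(eM)^{\#J}}{(\#J)!}\prod_{j\in J}\rho(x_j)\le e^{eM}e^{-\nu_X(\rho)}\prod_{j=1}^n(1+\rho(x_j))\le e^{eM}.\qedhere\]
\end{proof}

The next lemma shows that $G_\cA$ detects each individual modification.

\begin{lemma}\label{lsmear}
The following holds if $C_0=C_0(\Lambda,\beta_0)$ is large enough. Let $H(X)<\infty$, let $X'$ be a modification of $X$, and let $J=J(X,X')$. Suppose that $\cA$ is invariant under permutations of the coordinates, and that it contains $X^{J,Y}$ for all $Y\in\Pi:=\prod_{j\in J}B_1(x_j')$. Then
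\[\log G_\cA(X)\ge\beta\big(H(X)-H(X')-W(X,X')\big).\]
\end{lemma}
\begin{proof}
We may assume that $H(X')<\infty$. Let $k=\#J$ and
\[N_j=\#\{i\in J:\ |x_i'-x_j'|<2\},\qquad q=\#\{(i,j)\in J^2:\ |x_i'-x_j'|\le\tfrac12\}.\]
We keep only the term of $G_\cA$ indexed by $J$. Its integrand $F(Y)$ is a symmetric function of $Y$. If $(y_j)_j$ and a rearrangement $(y_{\sigma(j)})_j$ both lie in $\Pi$, then $|x'_{\sigma(j)}-x_j'|<2$ for every $j$. So the $k!$ sets obtained from $\Pi$ by permuting coordinates cover each point at most $\prod_jN_j$ times. It follows that
\begin{align}\label{eq_perm}
G_\cA(X)\ge\prod_{j\in J}N_j^{-1}\int_\Pi F\,dA^{\otimes k}.
\end{align}

The measure $dA^{\otimes k}$ is a probability measure on $\Pi$. Averaging over $\Pi$ increases each term $V(x_j')$, $j\in J$, by at most $\Lambda$. It increases no pair interaction, by superharmonicity. Moreover, the mean of $-\log|\cdot-z|$ over a unit disk is at most $1/2$ for every $z$. So each of the $q-k$ off-diagonal pairs counted by $q$ has its interaction reduced by at least $\log2-1/2>1/6$. Thus
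\[\int_\Pi H(X^{J,Y})\,dA^{\otimes k}(Y)\le H(X')+(\Lambda+1)k-q/6.\]
Also $\rho(y_j)\ge\rho(x_j')/16$ on $\Pi$. By Jensen's inequality,
\begin{multline}\label{eq_jen}
\log\int_\Pi F\,dA^{\otimes k}\ge\beta\big(H(X)-H(X')-(\Lambda+1)k+q/6\big)\\
+\sum_{j\in J}\log\frac{\rho(x_j)\rho(x_j')}{16}.
\end{multline}

Partition the plane into squares of side $1/3$, and let $k_1,k_2,\dots$ be the numbers of points $x_j'$, $j\in J$, that they contain. Each square is within distance $2$ of boundedly many others. Hence $\sum_jN_j\le C'\sum_ik_i^2\le C'q$, with $C'$ absolute. The inequality $\log N\le\eta N+\log(1/\eta)$, with $\eta=\beta_0/(6C')$, gives
\[\sum_{j\in J}\log N_j\le\beta q/6+k\log(1/\eta).\]
Combining this with \eqref{eq_perm} and \eqref{eq_jen}, we obtain
\[\log G_\cA(X)\ge\beta\big(H(X)-H(X')\big)-C''\beta k+\sum_{j\in J}\log\big(\rho(x_j)\rho(x_j')\big),\]
where $C''=C''(\Lambda,\beta_0)$. Since $r\ge1$, it suffices to take $C_0=\max\{1,C'',4/\beta_0\}$.
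\end{proof}

\subsection{Approximation by stable configurations}

\begin{prop}\label{pstab}
Let $T$ be bounded and nonempty, $r\ge1$ and $s\ge|T_r|$. There is an event $\cG=\cG(T,r,s)$, with $\pp(\cG)\ge1-e^{-\beta r^2s}$, on which $H(X)<\infty$ and the following hold.
\begin{enumerate}[label=(\alph*)]
\item $X$ has a $(T,r)$-stable modification $X'$ such that
\[H(X')\le H(X),\qquad W(X,X')\lesssim r^2s,\qquad\#J(X,X')\lesssim s.\]
\item $\nu_X(\rho)\lesssim\beta r^2s$.
\item $H(X)-H(X'')-W(X,X'')\lesssim r^2s$ for every modification $X''$ of $X$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\cG$ be the event that $H(X)<\infty$ and
\begin{align}\label{eq_good}
\log G(X)\le\nu_X(\rho)+eM+\beta r^2s.
\end{align}
Lemma \ref{lswap} and Markov's inequality give the bound on its probability.

Fix $X\in\cG$. The function $H+2W(X,\cdot)$ is lower semicontinuous on the compact set $\prod_j(\Sigma\cup\{x_j\})$ of modifications of $X$. Let $X'$ be a minimizer, and put $W=W(X,X')$. Comparison with $X$ gives $H(X')+2W\le H(X)$. Comparison with $(X')^{j\to y}$, together with the triangle inequality, shows that $X'$ is $(T,r)$-stable. By Lemma \ref{lsmear},
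\[\beta W\le\beta\big(H(X)-H(X')-W\big)\le\log G(X).\]
On the other hand, by \eqref{eq_s2}, \eqref{eq_count} and $C_0\beta\ge1$,
\begin{align}\label{eq_abs}
\nu_X(\rho)\le\nu_{X'}(\rho)+\#J(X,X')\le C|T_r|+\beta W/2.
\end{align}
Inserting both bounds into \eqref{eq_good}, we get
\[\beta W/2\le C|T_r|+eM+\beta r^2s\lesssim\beta r^2s.\]
With \eqref{eq_count}, this proves (a). Now \eqref{eq_abs} gives (b). Then \eqref{eq_good} gives $\log G(X)\lesssim\beta r^2s$, and (c) follows from Lemma \ref{lsmear}.
\end{proof}

The upper bounds stated in the introduction will be derived from the next theorem, which makes no assumption on the shape of the window.

\begin{theorem}\label{tgen}
Let $T$ be bounded and nonempty, $r\ge1$ and $s\ge|T_r|$. With probability at least $1-e^{-\beta r^2s}$, all windows $\Omega$ with $\partial\Omega\subseteq T$ satisfy $|D_n(\Omega)|\le C_1s$, where $C_1=C_1(Q,\beta_0)$.
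\end{theorem}
\begin{proof}
Let $X\in\cG(T,r,s)$ and take $X'$ as in Proposition \ref{pstab}(a). By Corollary \ref{cstable},
\[|D_X(\Omega)|\le|D_{X'}(\Omega)|+\#J(X,X')\lesssim s.\qedhere\]
\end{proof}

\subsection{Overcrowding and confinement}
Sharper forms of the following two estimates are known under other assumptions on $Q$; see \cite[Theorem 1]{Th} for (a) and \cite{Am2,Th2} for (b). We include proofs because we assume no regularity of $Q$ away from $S$.

\begin{lemma}\label{lover}
\begin{enumerate}[label=(\alph*)]
\item There is a constant $C$ such that for $x\in\C$, $R\ge1$ and $t\ge CR^2$,
\[\pp\big(\nu_X(B_R(x))\ge t\big)\le\exp\big(-\beta t^2\log(t/R^2)/C\big).\]
\item $\pp(\max_j|x_j|\ge n)\le e^{-\beta n}$.
\end{enumerate}
\end{lemma}
\begin{proof}
We use the maximum principle in the following form. An upper semicontinuous function on $\C$ that is subharmonic off $\Sigma$ and tends to $-\infty$ at infinity attains its maximum at a point of $\Sigma$.

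(a) Take $T=\{x\}$ and $r=R$, and write $B=B_R(x)$. Suppose that $H(X)<\infty$ and $k:=\nu_X(B)\ge C'R^2$, where $C'$ is a large constant. Fix $x_j\in B$. Let $f$ be the potential $h$ with the $k$ point charges in $B$ omitted, and let
\[F=f+\tfrac k2\log|\cdot-x_j|.\]
Then $F$ attains its maximum at some $y\in\Sigma$. Put $d=|y-x_j|>0$. Averaging $F$ over the circle of radius $\sqrt k$ about any point $z$, and using \eqref{eq_mean}, we find
\[f(y)+\tfrac k2\log d\ge f(z)-\tfrac{\Lambda k}2+\tfrac k2\log\sqrt k.\]
The choice $z=y$ gives $d\ge e^{-\Lambda}\sqrt k$. So $d/R$ is as large as we wish, and in particular $y\notin B$. The choice $z=x_j$ gives
\[f(y)-f(x_j)\ge-\tfrac{\Lambda k}2-\tfrac k2\log(d/R).\]
The other points $x_i\in B$ satisfy $|y-x_i|\ge d/2$ and $|x_j-x_i|\le2R$. Hence, for $C'$ large,
\[h_j(y)-h_j(x_j)\ge(k-1)\log\frac d{4R}-\frac{\Lambda k}2-\frac k2\log\frac dR\ge\frac k4\log\frac dR.\]
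Moreover, $\omega(x_j)+\omega(y)\lesssim R^2\log(d/R)$. By \eqref{eq_move}, again for $C'$ large,
\[H(X)-H(X^{j\to y})-\omega(x_j)-\omega(y)\ge\frac k4\log\frac dR\gtrsim k\log\frac k{R^2}.\]

If $\nu_X(B)\ge t\ge2C'R^2$, we repeat this move until fewer than $t/2$ particles remain in $B$. The resulting modification $X''$ satisfies
\[H(X)-H(X'')-W(X,X'')\gtrsim t^2\log(t/R^2).\]
Let $s=\eta R^{-2}t^2\log(t/R^2)$, with $\eta$ a small constant. Then $s\ge|T_R|$ once $t/R^2$ is large, and Proposition \ref{pstab}(c) shows that $X\notin\cG(T,R,s)$.

(b) Take $T=\{0\}$, $r=1$ and $s=n$. Suppose that $H(X)<\infty$ and $|x_j|\ge n$. By \ref{c1},
\[\zeta(x_j)\gtrsim n\log(|x_j|/\sqrt n)\gtrsim n\log|x_j|.\]
Let $y\in\Sigma$ be a point where $h_j$ attains its maximum over $\C$. By \eqref{eq_move}, moving $x_j$ to $y$ lowers $H$ by at least $\zeta(x_j)$, whereas $\omega(x_j)+\omega(y)\lesssim\log|x_j|$. The difference is $\gtrsim n\log n$, so $X\notin\cG(T,1,n)$ for large $n$.
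\end{proof}

\subsection{Discrepancy}

\begin{prop}\label{pcurve}
There is a constant $C$ with the following property. Let $\Gamma$ be a nonempty compact connected set with $\hh(\Gamma)\le L$, where $L\ge1$, and let $t\ge CL$. With probability at least $1-e^{-\beta\Phi(t,L)/C}$, all windows with $\partial\Omega\subseteq\Gamma_1$ satisfy $|D_n(\Omega)|<t$.
\end{prop}
\begin{proof}
All these windows lie in one disk $B$ of radius $2L$, and $m(B)\le4\Lambda L^2$. Suppose that $t\ge C_2L^2$, with $C_2$ a large constant. Then $|D_n(\Omega)|\ge t$ forces $\nu_X(B)\ge t$, and Lemma \ref{lover}(a) gives the claim.

Now suppose that $t<C_2L^2$, and let $T=\Gamma_1$. By Lemma \ref{lgeo}(b), $|T_r|\le C_3r(L+r)$ for all $r\ge1$. Let $s=t/(2C_1)$, and define $r>0$ by $C_3r(L+r)=s$. Then $r\ge1$ if $C$ is large. Since $(L+r)^2\asymp L^2+t$,
\[r^2s\asymp\frac{t^3}{L^2+t}\asymp\Phi(t,L).\]
The claim follows from Theorem \ref{tgen}.
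\end{proof}

The choice $\Gamma=\partial\Omega$ proves Theorem \ref{tjlm}(a).

\begin{proof}[Proof of Theorem \ref{tall}(a)]
It is enough to treat integer values of $L$. By Lemma \ref{lover}(b), outside an event of probability $e^{-\beta n}$, the measures $\nu_X$ and $m$ are both carried by $B_n(0)$. So we need only consider windows that meet this disk.

Let $\Omega$ be such a window, with connected boundary of length at most $L$. Consider the closed unit squares centered at points of $\Z^2$ that meet $\partial\Omega$. Their union is connected, and by Lemma \ref{lgeo}(b) there are $O(L)$ of them. Walking around a spanning tree, we obtain a polygonal path $\Gamma$ through their centers with $O(L)$ steps, each going to one of the eight neighboring lattice points. The path starts in $B_{n+L+1}(0)$, and $\partial\Omega\subseteq\Gamma_1$. There are at most $n^2e^{C_4L}$ such paths.

Apply Proposition \ref{pcurve} to each of them with $t=K\Psi(L,\tau)$, where $K$ is a large constant. By Lemma \ref{lphi}, each exceptional event has probability at most $\exp(-K^2\beta(L+\tau)/C_5)$. Since $\beta\tau=\log n$, the total over all paths and all $L$ is at most
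\[\sum_{L\ge1}n^2e^{C_4L}\exp\big(-K^2(\beta_0L+\log n)/C_5\big).\]
This is less than $n^{-3}$ if $K$ is large, and $n^{-3}+e^{-\beta n}\le n^{-2}$ for large $n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tlow}]
For large $n$ we have $\beta_n\ge1$ and $\tau\le1/c$, so $\Psi(L,\tau)\lesssim_cL$ for $L\ge1$. Hence \eqref{eq_low} follows from Theorem \ref{tall}(a) and the Borel--Cantelli lemma.

If $Q$ is $C^2$ near $S$ and $\Omega$ is fixed, the uniform continuity of $\Delta Q$ gives
\[\sup_{p\in\C}\Big|n\mu(p+\Omega/\sqrt n)-\tfrac n\pi\Delta Q(p)\big|(p+\Omega/\sqrt n)\cap S\big|\Big|\longrightarrow0.\]
We apply \eqref{eq_low} to the windows $\sqrt n\,p+\Omega$, and note that $\hh(\partial\Omega)\ge1$ when $|\Omega|\ge2$.
\end{proof}

\begin{rema}\label{rdisc}
Let $\Omega$ be any fixed window. Apply Theorem \ref{tgen} with $T=(x+\partial\Omega)_1$, $r=1$ and $s=|T_1|+4\tau$, for each $x\in\Z^2\cap B_{2n}(0)$. Together with Lemma \ref{lover}(b), this shows that under \eqref{eq_lt}, almost surely,
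\[\limsup_{n\to\infty}\sup_{x\in\C}|D_n(x+\Omega)|\lesssim_c|(\partial\Omega)_1|.\]
When $\partial\Omega$ is lower Ahlfors regular at scale $\eta$ with constant $\kappa$, one has $|(\partial\Omega)_1|\lesssim\kappa^{-1}(1+1/\eta)\hh(\partial\Omega)$ by \cite[Corollary 2.8]{MaRo}. So the logarithmic factors can be removed from \cite[Theorem 4.4]{MaRo} as well.
\end{rema}

\section{Lower bounds for the discrepancy}\label{slow}

In this section we also assume \ref{c3}. Thus, for $x\in\sqrt nB_*$, the disk $B_{\delta\sqrt n}(x)$ lies in $\Sigma$ and $m\ge\lambda\,dA$ on it.

\subsection{The perimeter term}

\begin{prop}\label{pcomb}
Every configuration satisfies $\cD_n(L)\gtrsim L$ for $1\le L\le\sqrt n$. Moreover, for any sequence $\beta_n\ge\beta_0$ there are deterministic Jordan polygons $\Omega$, of arbitrarily large area, such that almost surely
\[\limsup_{n\to\infty}|D_n(\sqrt n\,p_*+\Omega)|\gtrsim\hh(\partial\Omega).\]
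\end{prop}
\begin{proof}
Translate so that $p_*=0$. Let $\kappa=\lambda/(2\pi)$, and let $q=\lceil2\Lambda/\kappa\rceil$. For an integer $1\le\ell\le\delta\sqrt n/2$, the rectangle $R=[0,\ell]\times[0,1]$ has $m(R)\ge2\kappa\ell$. If $\nu_X(R)\le\kappa\ell$, then $|D_X(R)|\ge\kappa\ell$.

Otherwise, choose $\lceil\kappa\ell\rceil\le\ell$ particles in $R$, and for each of them a column $[\frac iq,\frac{i+1}q]\times[0,1]\subseteq R$, $i\in\Z$, that contains it. Let $\Omega$ be the union of these columns with $[0,\ell]\times[0,\frac1q]$. Then $m(\Omega)\le2\Lambda\ell/(\pi q)\le\kappa\ell/2$, so $D_X(\Omega)\ge\kappa\ell/2$.

In both cases we have found a Jordan polygon with perimeter at most $6\ell$, area at least $\ell/q$, and $|D_X|\ge\kappa\ell/2$. This proves the first claim for $L\ge6$. For $L<6$, use a small disk around a particle.

For fixed $\ell$, the polygon belongs to a finite list that does not depend on $n$ or $X$. So some $\Omega$ in the list satisfies $\sum_n\pp_n^{\beta_n}(|D_n(\Omega)|\ge\kappa\ell/2)=\infty$. The second Borel--Cantelli lemma completes the proof.
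\end{proof}

\subsection{Moving a layer of particles}

\begin{lemma}\label{lcost}
Let $X$ be $(T,r)$-stable, $K\ge1$ and $0<\ell\le r$. Let $J$ be a set of indices, and suppose that for each $j\in J$ we have $x_j\in T_{Kr}$ and are given a disk $B_\ell(b_j)\subseteq\Sigma\cap B_{Kr}(x_j)$. Then there is $Y\in\prod_{j\in J}B_\ell(b_j)$ such that
\[H(X^{J,Y})-H(X)\lesssim_K\#J\cdot r^2\log(er/\ell).\]
\end{lemma}
\begin{proof}
By \eqref{eq_s1}, $|E|\lesssim_Kr$ on $T_{2Kr}$, and
\begin{align}\label{eq_nb}
\nu_X(B_{4Kr}(x_j))\lesssim_Kr^2,\qquad j\in J.
\end{align}
Split $-\log|\cdot|=g+g_0$, where $g=-\log|\cdot|*\phi_r$. By Newton's theorem, $g_0$ vanishes outside $B_{2r}(0)$, and $0\le g_0(x)\le\log^+(4r/|x|)$. Put $I(\sigma)=\iint g(x-y)\,d\sigma(x)\,d\sigma(y)$. By \eqref{eq_zeta},
\[H(X)=\sum_{i\ne j}g_0(x_i-x_j)+\sum_j(\zeta-2g_0*m)(x_j)+I(\nu_X-m)+\mathrm{const}.\]
Choose the points $y_j\in B_\ell(b_j)$ independently and uniformly. It suffices to bound the expected increase of each of the three terms.

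In the first term, only pairs with an index in $J$ change. By \eqref{eq_nb}, for each $j\in J$ only $O_K(r^2)$ other particles can end up within distance $2r$ of $y_j$. For any $z$, the expectation of $g_0(y_j-z)$ is at most the mean of $\log(4r/|x|)$ over $B_\ell(0)$, which is $\log(4r/\ell)+1/2$. This gives the required bound.

The second term increases by $O(\#J\cdot r^2)$, because $\zeta(y_j)=0\le\zeta(x_j)$ and $0\le g_0*m\lesssim r^2$.

With $\sigma=\sum_{j\in J}(\delta_{y_j}-\delta_{x_j})$, the third term increases by
\[-2\int h*\phi_r\,d\sigma+I(\sigma).\]
The segments $[x_j,y_j]$ lie in $T_{2Kr}$ and have length at most $Kr$, so the integral is $O_K(\#J\cdot r^2)$. To bound $I(\sigma)$, note that $\sigma*\chi_r=-\dv F$ for the vector field
\[F(x)=\sum_{j\in J}(y_j-x_j)\int_0^1\chi_r\big(x-x_j-\theta(y_j-x_j)\big)\,d\theta.\]
Let $u=\log|\cdot|*\chi_r*\sigma$. Since $\sigma$ has total mass zero,
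\[I(\sigma)=\frac1{2\pi}\int|\nabla u|^2=-\int\nabla u\cdot F.\]
By the Cauchy--Schwarz inequality, $I(\sigma)\le2\pi\|F\|_2^2\le2\pi\|F\|_1\|F\|_\infty$. Finally, $\|F\|_1\le Kr\,\#J$, and $\|F\|_\infty\lesssim_Kr$ by \eqref{eq_nb}.
\end{proof}

For a disk $B$ and $t>0$, consider the events
\[\cS^+(B,t)=\{\nu_X(B)\ge m(B)+t\},\qquad\cS^-(B,t)=\{\nu_X(B)\le(m(B)-t)^+\}.\]

\begin{prop}\label{pforce}
There are positive constants $C_6,\varepsilon_0$ with the following property. Let $B=B_L(x)$ with $x\in\sqrt nB_*$, $2\le L\le\varepsilon_0\sqrt n$ and $2L\le t\le\varepsilon_0n$. Write $\Phi=\Phi(t,L)$, and let $\cS$ be either of the events $\cS^\pm(B,t)$. Let $\cA,\cB\subseteq\C^n$ be Borel sets, with $\cA$ invariant under permutations. Suppose that $\cA$ contains every element of $\cS$ that differs from some element of $\cB$ in at most $C_6\Phi$ coordinates. Then
\[\pp(\cB)\le e^{-\beta\Phi}+e^{C_6\beta\Phi}\,\pp(\cA).\]
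\end{prop}
\begin{proof}
Translate so that $x=0$, and write $B_R=B_R(0)$, which is empty if $R\le0$. Define $r>0$ by $r(L+r)=t$, so that $1\le r\le\sqrt t$. Let $T=\partial B$ and $s=\max\{|T_r|,\Phi/r^2\}$. Then
\[|T_r|\asymp t,\qquad\Phi\asymp r^2t\log(e+r/L),\qquad r^2s\asymp\Phi.\]
The event $\cG=\cG(T,r,s)$ has probability at least $1-e^{-\beta\Phi}$. Fix $X\in\cB\cap\cG$, and let $X'$ be the stable modification given by Proposition \ref{pstab}(a).

\smallskip
\noindent\emph{Step 1: Counting the particles in a layer.} Let $K\ge2$ be a constant to be chosen. We then take $\varepsilon_0$ so small that $L+(K+2)r\le\delta\sqrt n$. By \eqref{eq_s3},
\[\nu_{X'}(B_{L+Kr})\ge m(B)+\lambda Kr(L+Kr)-Cr(L+Kr)\log K,\]
and, if $Kr<L$,
\[\nu_{X'}(B_{L-Kr})\le m(B)-\lambda KrL+CrL\log K.\]
Here $C$ does not depend on $K$. Fix $K$ so that $\lambda K-C\log K\ge2$. Then, in all cases,
\begin{align}\label{eq_layer}
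\nu_{X'}(B_{L+Kr})\ge m(B)+t,\qquad\nu_{X'}(B_{L-Kr})\le(m(B)-t)^+.
\end{align}

\noindent\emph{Step 2: Moving the layer.} Let $\ell=\min\{r,L\}/4$, and write $x_j'=|x_j'|e^{i\theta_j}$. For $\cS^+$, set
\[J=\{j:\ L-1\le|x_j'|<L+Kr\},\qquad b_j=(L-1-\ell)e^{i\theta_j}.\]
For $\cS^-$, set
\[J=\{j:\ L-Kr\le|x_j'|<L+1\},\qquad b_j=(L+1+\ell)e^{i\theta_j}.\]
By \eqref{eq_s2}, $\#J\lesssim t$. Lemma \ref{lcost} applies to $X'$ with $K+2$ in place of $K$, and $\log(er/\ell)\asymp\log(e+r/L)$. It yields a modification $X''=(X')^{J,Y}$ with
\[H(X'')-H(X)\lesssim\Phi,\qquad W(X,X'')\le W(X,X')+W(X',X'')\lesssim\Phi.\]
In particular, $\#J(X,X'')\lesssim\Phi$ by \eqref{eq_count}.

In the first case, all particles of $X'$ in $B_{L+Kr}$ now lie in $B_{L-1}$. In the second case, the only particles left in $B_{L+1}$ are those of $X'$ in $B_{L-Kr}$. By \eqref{eq_layer}, $X''$ belongs to $\cS$, and it remains in $\cS$ when its points are displaced by less than $1$.

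\smallskip
\noindent\emph{Step 3: Conclusion.} If $C_6$ is large, the hypothesis on $\cA$ allows us to apply Lemma \ref{lsmear} to $X''$. Together with Proposition \ref{pstab}(b), this gives
\[e^{-\nu_X(\rho)}G_\cA(X)\ge e^{-C'\beta\Phi},\qquad X\in\cB\cap\cG,\]
with $C'$ independent of $C_6$. By Lemma \ref{lswap}, $\pp(\cB\cap\cG)\le e^{C'\beta\Phi+eM}\pp(\cA)$. Since $M\lesssim t\lesssim\beta\Phi$, the proof is complete.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tjlm}(b)]
Proposition \ref{pforce}, with $\cB=\C^n$ and $\cA=\cS$, gives
\[\pp(\cS)\ge(1-e^{-\beta\Phi})e^{-C_6\beta\Phi}.\]
Since $t\ge2L\ge4$, we have $\Phi\ge t\ge1$. So the first factor is at least $1-e^{-\beta_0}$, and it can be absorbed by enlarging the constant in the exponent.
\end{proof}

\subsection{Discrepancy}
It remains to pass from one disk to many. No independence between distant disks is needed.

\begin{lemma}\label{lmany}
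There is a constant $\varepsilon_1>0$ with the following property. Let $\tau=\beta^{-1}\log n$ and $2\le L\le\varepsilon_1\tau/11$. Then there is $t\asymp\Psi(L,\tau)$ such that, for either sign, with probability at least $1-2n^{-\varepsilon_1}$, the event $\cS^\pm(B_L(x),t)$ occurs for some $x\in\sqrt nB_*$.
\end{lemma}
\begin{proof}
We may assume that $C_6\ge1$. Let $\varepsilon_1=1/(8C_6)$, and define $t$ by $\Phi:=\Phi(t,L)=\varepsilon_1\tau$. Since $\Phi(2L,L)\le11L$, we have $t\ge2L$. Since $\tau\asymp L+\tau$, Lemma \ref{lphi} gives $t\asymp\Psi(L,\tau)$. Also $L\le t\le\Phi\lesssim\log n$. So for large $n$ Proposition \ref{pforce} applies, and we can choose $N\ge\sqrt n$ disjoint disks of radius $L$ with centers in $\sqrt nB_*$.

Let $\cS_1,\dots,\cS_N$ be the corresponding events, for the given sign, and let $\cB$ be the event that none of them occurs. Let $\cA_i$ be the event that $\cS_i$ occurs and that at most $2C_6\Phi$ of the events $\cS_1,\dots,\cS_N$ occur. Changing $k$ coordinates alters the number of particles in at most $2k$ of the disks. Hence each pair $\cA_i,\cB$ satisfies the hypothesis of Proposition \ref{pforce}.

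By construction, $\sum_i\pp(\cA_i)\le2C_6\Phi$. Choosing the index $i$ for which $\pp(\cA_i)$ is smallest, we get
\[\pp(\cB)\le n^{-\varepsilon_1}+n^{1/8}\cdot\frac{2C_6\Phi}{\sqrt n}\le2n^{-\varepsilon_1}.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{tall}(b)]
There are $O(\log n)$ integers in $[2,\varepsilon_1\tau/11]$. So with probability at least $1-n^{-\varepsilon_1/2}$, the conclusion of Lemma \ref{lmany}, with the sign $+$, holds for all of these radii. We work on this event. Let $1\le L\le\sqrt n$ and $L'=\lceil L\rceil+1\le3L$.

If $L'>\varepsilon_1\tau/11$, then $\Psi(L,\tau)\lesssim L$, and Proposition \ref{pcomb} applies. Otherwise, some disk $B$ of radius $L'$ has $D_n(B)\gtrsim\Psi(L,\tau)$. A square grid of side $L/4$ partitions $B$ into boundedly many convex pieces, each with perimeter at most $L$. One of these pieces has discrepancy $\gtrsim\Psi(L,\tau)$.
\end{proof}

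\begin{proof}[Proof of Corollary \ref{cnec}]
Choose a subsequence along which $\tau_n=\beta_n^{-1}\log n\to\infty$ and $\sum n^{-\varepsilon_1}<\infty$. By the Borel--Cantelli lemma, almost surely, both of the following applications of Lemma \ref{lmany} succeed for all large $n$ in the subsequence.

First take the sign $-$ and $L=\tau_n^{1/5}$. Then $t\gtrsim(\tau_nL^2)^{1/3}=L^{7/3}$, which eventually exceeds $\Lambda L^2\ge m(B_L(x))$. So we obtain $p_n\in B_*$ such that the disk with center $p_n$ and radius $\tau_n^{1/5}/\sqrt n$ contains no particles.

Next take the sign $+$ and $L=2$. We obtain $p_n'\in B_*$ with
\[\#\big[B_{2/\sqrt n}(p_n')\big]\gtrsim\Psi(2,\tau_n)\longrightarrow\infty.\]
Pass to a further subsequence along which $p_n$ and $p_n'$ converge. For all other $n$, define $p_n$ and $p_n'$ to be the respective limits.
\end{proof}

\end{document}
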